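# The critical smoothness for absolutely continuous spectrum of quasi-periodic and limit-periodic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how smooth a weak almost periodic potential must be in order to force absolutely continuous spectrum. For almost every frequency vector in $\mathbb T^d$, the critical Hölder exponent is $d$. If $s>d$, every small $C^s$ potential has some absolutely continuous spectrum. If $s<d$, a prevalent $C^s$ potential has uniformly positive Lyapunov exponent at every nonzero coupling, and exhibits Anderson localization for almost every coupling and phase. For limit-periodic potentials that are approximated to within $q^{-s}$ by $q$-periodic ones, the same transition occurs at $s=1$. The main tool is a nonnegative local density for the energy-averaged Lyapunov exponent, which obeys a conservation law.

## 1. Introduction

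We study the operators
$$(H_{f,x}u)(n)=u(n+1)+u(n-1)+f(S^nx)u(n)$$
on $\ell^2(\mathbb Z)$. Here $S$ is a translation of a compact group $X$ with Haar measure $\mu$, and $f:X\to\mathbb R$. We write $L(E;f)$ for the Lyapunov exponent, and we consider two settings.

**(QP)** $X=\mathbb T^d$ and $Sx=x+\alpha$, with $\alpha$ of *Roth type*: for every $\tau>d$ there is $\kappa>0$ such that $\|k\cdot\alpha\|_{\mathbb R/\mathbb Z}\ge\kappa|k|^{-\tau}$ for all $k\in\mathbb Z^d\setminus\{0\}$. Almost every $\alpha$ is of Roth type. The space $C^s$, with norm $\|\cdot\|_s$, is the usual Hölder space.

**(LP)** $X=\varprojlim\mathbb Z/q_n\mathbb Z$ and $Sx=x+1$, where $1=q_0<q_1<\cdots$, $q_n\mid q_{n+1}$, and $\log q_{n+1}/\log q_n\to1$. We put $d=1$. The space $C^s$ is defined by the norm
$$\|f\|_s=\|f\|_\infty+\sup_n q_n^s\operatorname{dist}_\infty\big(f,\{q_n\text{-periodic functions}\}\big).$$

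Fillman, Ong and VandenBoom [FOV] asked to what extent one can characterize the phase transition that limit-periodic operators undergo as the rate of periodic approximation slows down. The quasi-periodic counterpart is to find the smoothness needed in the Dinaburg–Sinai theorem. We locate the threshold for absolutely continuous (a.c.) spectrum in both problems.

### Previous results

In (QP), small analytic potentials have a.c. spectrum (Dinaburg–Sinai [DS]), and in fact purely a.c. spectrum (Eliasson [E]). Cai [C] extended this to $C^k$ for large $k$. Cai, Lv and Wang [CLW] proved reducibility for $k>14\tau+2$. Wang and You [WY] recently obtained purely a.c. spectrum for special rough potentials, such as Weierstrass functions.

In the opposite direction, Avila and Damanik [AD] proved that a generic *continuous* $f$ has no a.c. spectrum. For $d=1$, $s<1/2$ and one prescribed phase, Damanik and Gorodetski [DG] proved that pure point spectrum is dense in $C^s$. They suspected that $1/2$ is the threshold, and asked whether small $C^s$ potentials with $s>1/2$ are always free of eigenvalues.

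In (LP), sufficiently fast exponential approximation gives purely a.c. spectrum. This goes back to Pastur–Tkachenko and Egorova; see [DF, GS]. Building on work of Last [L], the paper [FOV] gives a criterion that yields a.c. spectrum for small potentials when $s>1$. Pöschel [P] constructed localized examples at large coupling. Avila [A] proved that positivity of $L$ at all energies and nonzero couplings is dense in the uniform norm, with no polynomial rate of approximation.

### Results

**Theorem 1.** *Assume (QP) or (LP), and let $0<s<d$ and $\varepsilon>0$. There are a constant $A$ and a random function $g$, whose law has compact support in $\{\|g\|_s\le\varepsilon\}$, such that for every $f\in C^s$ the following hold almost surely.*

*(i) There is $c>0$ such that*
$$L\big(E;\lambda(f+g)\big)\ge c\,\min(|\lambda|,|\lambda|^{-1})^A\qquad\text{for all }E\in\mathbb R\text{ and all }\lambda\ne0 .$$

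*(ii) For almost every $(\lambda,x)\in\mathbb R\times X$, the operator $H_{\lambda(f+g),x}$ has pure point spectrum with exponentially decaying eigenfunctions.*

Thus (i) and (ii) hold on a subset of $C^s$ that is dense, and prevalent in the sense of [HSY].

**Theorem 2.** *Assume (QP) or (LP), and let $s>d$. If $\|f\|_s$ is small enough, then $H_{f,x}$ has nonempty a.c. spectrum for every $x$.*

Theorem 1 is the main result, and Theorem 2 shows that its exponent is sharp. In (LP), Theorem 2 follows from [FOV]. In (QP) it follows from a classical KAM scheme, which we include because we know no reference with this exponent.

Theorem 1 answers the Damanik–Gorodetski question negatively for all $s\in(1/2,1)$ and almost every $\alpha$. It shows that the power of the period in the criterion of [FOV] for a.c. spectrum cannot be lowered. On $\mathbb T^d$, $d\ge2$, it gives $C^{d-1}$ potentials that localize at arbitrarily weak coupling. It also extends the Avila–Damanik theorem up to the critical exponent.

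**Corollary 3.** *For $0<s<d$ and a residual set of $f\in C^s$, no $H_{f,x}$ has a.c. spectrum.*

*Proof.* By [AD], $f\mapsto\operatorname{Leb}\{E:L(E;f)=0\}$ is upper semicontinuous in the uniform norm. Its zero set is therefore a $G_\delta$ in $C^s$, and it is dense by Theorem 1. For every $x$, the a.c. spectrum is the essential closure of $\{L=0\}$ [S1, LS]. ∎

We do not treat the endpoint $s=d$, frequencies that are not of Roth type, or CMV matrices. Theorem 2 does not assert that the spectrum is purely a.c.

### Method

A tiny random perturbation makes the average of $L$ over each energy window of width $1/T$ at least $T^{-C}$. This "Lyapunov mass" may be hidden in very small gaps. We spread it out by adding a slowly varying staircase of height about $1/T$, which shifts the energy by different amounts in different regions of space. Every window of width $T^{-1-\sigma}$ then has almost the same lower bound. Iterating gives a pointwise bound.

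The staircase must vary on a spatial scale slightly longer than $T$. Its $C^s$ norm is therefore about $T^{-1+s/d}$, which explains the threshold.

The difficulty is that the mass $T^{-C}$ is far smaller than the error made by cutting the operator into blocks. Section 2 overcomes this with a nonnegative local density for the mass. Its mean value identity is a polarized form of an identity of Kotani theory [S1]. Its conservation law comes from a Hankel transform of the kind used in the supersymmetric transfer operator of Campanino and Klein [CK]. Random multiscale sampling functions were used earlier by Chulaevsky [Ch] at large coupling, and in [DG].

## 2. A local density for the Lyapunov exponent

A number $\sigma\in(0,1/100]$ will be fixed in Section 3. Throughout, $T$ is large and
$$T'=T^{1+\sigma},\qquad R=T^{\sigma^2}.$$
A quantity is *negligible*, written $\mathrm{negl}$, if it is $O_p(T^{-p})$ for every $p$, uniformly in the other variables.

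### 2.1 Definition

Let $H$ be the Schrödinger operator with a bounded potential $V$. For $\eta=\operatorname{Im}z>0$ put
$$m_n(z)=\langle\delta_n,(H_{[n,\infty)}-z)^{-1}\delta_n\rangle,\qquad M_n=-1/m_n=z-V(n)+m_{n+1}.\tag{1}$$
We use the standard bounds
$$|m_n|\le\eta^{-1},\qquad \operatorname{Im}m_n\ge\frac{\eta}{(|z|+\|V\|_\infty+2)^2},\qquad |m_n^V-m_n^{V'}|\le\frac{\|V-V'\|_\infty}{\eta^2}.\tag{2}$$
For $\eta\le1$, the Combes–Thomas estimate shows that replacing $[n,\infty)$ by $[n,n+r)$ changes $m_n$ by at most $C\eta^{-2}e^{-c\eta r}$. In particular,
$$|m_n^V-m_n^{V'}|\le C\eta^{-2}e^{-c\eta r}\quad\text{if }V=V'\text{ on }[n,n+r).\tag{3}$$

For $\psi\in C_c^\infty(\mathbb R)$ let $\hat\psi(z)=\int\psi(t)e^{-itz}dt$ and $\psi_t=\psi(\cdot-t)$. If $F$ is analytic in the upper half-plane and polynomially bounded in $|z|+1/\eta$, set
$$F[\psi]=\frac1{2\pi}\int_{\mathbb R+i\eta}F(z)\hat\psi(z)\,dz .$$
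This does not depend on $\eta>0$. For $u\ge0$ we have $e^{iuz}[\psi]=\psi(u)$ and $(e^{iuz}F)[\psi_t]=F[\psi_{t-u}]$. If $F$ is bounded and $\operatorname{supp}\psi\subset(-\infty,0)$, then $F[\psi]=0$, as one sees by letting $\eta\to\infty$.

Define
$$Q_n(\psi)=\int_0^\infty\!\!\int_0^1\Big|e^{i\xi(vz+m_{n+1}(z))}[\psi]\Big|^2\,dv\,d\xi .$$
This is the squared norm of a Hilbert space vector that depends linearly on $\psi$. By Minkowski's inequality,
$$Q_n(\psi)^{1/2}\le\frac1{2\pi}\int_{\mathbb R+i\eta}|\hat\psi(z)|\,(2\operatorname{Im}m_{n+1}(z))^{-1/2}\,|dz|.\tag{4}$$

Fix $0\le\varphi\in C_c^\infty(1/2,1)$ with $\|\varphi\|_2=1$, and put
$$\psi^{E,T}(t)=T^{-1/2}\varphi(t/T)e^{iEt},\qquad e_n(E,T;V)=Q_n(\psi^{E,T}).$$
Note that $\hat\psi^{E,T}(z)=T^{1/2}\hat\varphi(T(z-E))$.

**Lemma 4.**

*(a) $0\le e_n(E,T;V)\le C(1+|E|+\|V\|_\infty)^2$.*

*(b) $e_n(E+h,T;V+h)=e_n(E,T;V)$ for every real constant $h$.*

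*(c) Let $|E|,\|V\|_\infty,\|V'\|_\infty\le2T$. Then $|e_n(E,T;V)-e_n(E,T;V')|$ is at most $CT^7\|V-V'\|_\infty$. It is at most $CT^7e^{-cr/T}$ if $V=V'$ on $(n,n+r]$.*

*Proof.* Part (a) follows from (2) and (4) with $\eta=1/T$. Part (b) follows from $m_n^{V+h}(z+h)=m_n^V(z)$, since the extra factor $e^{i\xi vh}$ has modulus one. For (c), argue as in (4) with $\eta=1/T$, using
$$\|e^{i\xi m}-e^{i\xi m'}\|_{L^2(d\xi)}\le|m-m'|\min(\operatorname{Im}m,\operatorname{Im}m')^{-3/2}.$$
This bounds the difference of the square roots by $CT^4\sup_{\operatorname{Im}z=1/T}|m^V_{n+1}-m^{V'}_{n+1}|$. Now apply (2), (3) and (a). ∎

**Lemma 5 (mean value).** *Let $V(n)=F(S^nx)$ with $F$ bounded and measurable. If $\operatorname{supp}\psi\subset(0,\infty)$, then*
$$\int_XQ_0(\psi)\,d\mu=\frac1\pi\int_{\mathbb R}L(E;F)\,|\hat\psi(E)|^2\,dE .$$

*Proof.* Expand the square and integrate in $\xi$ and $v$. This shows that $Q_0(\psi)$ is the integral of $(2\pi)^{-2}\hat\psi(z)\overline{\hat\psi(w)}$, over $z,w\in\mathbb R+i\eta$, against the kernel
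$$\int_0^1\frac{i\,dv}{v(z-\bar w)+m_1(z)-\overline{m_1(w)}}=\frac{i}{z-\bar w}\Big[\log\big(M_0(z)-\overline{M_0(w)}\big)-\log\big(m_1(z)-\overline{m_1(w)}\big)\Big].$$
All logarithms are principal, and their arguments lie in the upper half-plane. Since $m_1=-1/M_1$,
$$\log\big(m_1(z)-\overline{m_1(w)}\big)=\log\big(M_1(z)-\overline{M_1(w)}\big)-\log M_1(z)-\overline{\log M_1(w)}.$$
The branches agree at $z=w$, hence everywhere.

Put $\Lambda(z)=\int\log M_0(z)\,d\mu$. By stationarity, the mean of the kernel is
$$\frac{i}{z-\bar w}\big(\Lambda(z)+\overline{\Lambda(w)}\big)=\big(\Lambda(z)+\overline{\Lambda(w)}\big)\int_0^\infty e^{itz}\,\overline{e^{itw}}\,dt .$$
Using the support assumption, we obtain
$$\int Q_0(\psi)\,d\mu=2\operatorname{Re}\int_0^\infty(\Lambda e^{itz})[\psi]\,\overline{\psi(t)}\,dt=\frac1\pi\operatorname{Re}\int_{\mathbb R+i\eta}\Lambda(z)\hat\psi(z)\overline{\hat\psi(\bar z)}\,dz .$$
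Here $0<\operatorname{Im}\Lambda<\pi$, and $\operatorname{Re}\Lambda(z)=L(z;F)$ lies in $[0,\log(|z|+C)]$. By the Thouless formula, $L(E+i\eta;F)\to L(E;F)$ as $\eta\downarrow0$. Dominated convergence finishes the proof. ∎

### 2.2 The conservation law

Let $\mathcal K=L^2((0,\infty),d\xi/\xi)$, and let $J_1$ be the Bessel function. The operator
$$(Ub)(\xi)=\int_0^\infty\sqrt{\xi\xi'}\,J_1\big(2\sqrt{\xi\xi'}\big)\,b(\xi')\,\frac{d\xi'}{\xi'}$$
is unitary on $\mathcal K$. Indeed, the substitution $b(r^2/2)=r\tilde b(r)$ turns it into the Hankel transform of order one on $L^2(r\,dr)$. Termwise integration of the Bessel series gives
$$e^{-i\xi/M}=1-\int_0^\infty\sqrt{\xi\xi'}\,J_1\big(2\sqrt{\xi\xi'}\big)\,e^{i\xi'M}\,\frac{d\xi'}{\xi'}\qquad(\operatorname{Im}M>0).\tag{5}$$
The kernel of $U$ is bounded in modulus by $\xi\xi'$. Let $\Pi$ be multiplication by $1_{(0,1]}$. The Hilbert–Schmidt bound then gives $\|\Pi U\Pi\|\le1/2$.

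Put $a_n(\xi,t)=e^{i\xi m_n}[\psi_t]$ and $b_n(\xi,t)=e^{i\xi M_n}[\psi_t]$. From (1), (5) and the definition of $Q_n$,
$$b_n(\xi,t)=e^{-i\xi V(n)}a_{n+1}(\xi,t-\xi),\qquad a_n(\cdot,t)=\psi_t(0)-Ub_n(\cdot,t),\tag{6}$$
$$Q_n(\psi_t)=\int_0^\infty\!\!\int_{t-\xi}^t|a_{n+1}(\xi,u)|^2\,du\,\frac{d\xi}\xi .\tag{7}$$

Suppose that $\operatorname{supp}\psi\subset(0,\infty)$ and $t\ge0$, so that $\psi_t(0)=0$. Then $b_n(\cdot,t)$ is $O(\xi)$ at $0$ and decays exponentially, so it belongs to $\mathcal K$. Since $U$ is unitary, we may define the *flux*
$$\Phi_n(t)=\|a_n(\cdot,t)\|_{\mathcal K}^2=\|b_n(\cdot,t)\|_{\mathcal K}^2 .$$
Equations (6) and (7) give the conservation law
$$Q_n(\psi_{t'})-Q_n(\psi_t)=\int_t^{t'}\big(\Phi_{n+1}(u)-\Phi_n(u)\big)\,du\qquad(0\le t\le t').\tag{8}$$

The flux is controlled by the density. From $a_n=-Ub_n$ we get $\|\Pi a_n\|\le\frac12\Phi_n^{1/2}+\|(1-\Pi)b_n\|$, and hence
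$$\Phi_n\le8\|(1-\Pi)a_n\|^2+8\|(1-\Pi)b_n\|^2 .$$
For $\xi>1$ we have $[t,t+1]\subset[t+1-\xi,t+1]$ and $[t-\xi,t+1-\xi]\subset[t-\xi,t]$. So (6) and (7) imply
$$\int_t^{t+1}\Phi_n(u)\,du\le8Q_{n-1}(\psi_{t+1})+8Q_n(\psi_t).\tag{9}$$

Call a positive probability vector $w$ on $\mathbb Z$ *$\ell$-slow* if $e^{-1/\ell}\le w(n+1)/w(n)\le e^{1/\ell}$ for all $n$. Write $Q_w=\sum_nw(n)Q_n$ and $e_w=\sum_nw(n)e_n$.

**Lemma 6.** *Let $w$ be $\ell$-slow with $\ell\ge100$, and let $\operatorname{supp}\psi\subset(0,\infty)$. With an absolute constant $C$,*
$$e^{-C(t+1)/\ell}Q_w(\psi)\le Q_w(\psi_t)\le e^{C(t+1)/\ell}Q_w(\psi)\qquad(t\ge0).$$

*Proof.* We have $|w(n)-w(n-1)|\le\frac2\ell\min(w(n),w(n-1))$. Sum (8) by parts and use (9). For $t\le t'\le t+1$ this gives
$$|Q_w(\psi_{t'})-Q_w(\psi_t)|\le\frac{16}\ell\big(Q_w(\psi_t)+Q_w(\psi_{t+1})\big).$$
Taking $t'=t+1$ shows that $Q_w(\psi_{t+1})\le2Q_w(\psi_t)$. The right side is therefore at most $\frac{48}\ell Q_w(\psi_t)$. Iterate. ∎

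### 2.3 Refining the energy window

The next lemma says that mass seen at energy resolution $1/T$ is still seen, in the same place, at resolution $1/T'$.

**Lemma 7.** *Let $\|V\|_\infty\le T$ and let $w$ be $R^2T'$-slow. Let $\Gamma$ be a coset of $h\mathbb Z$ with $0<h\le1/T'$. Let $I\subset[-T,T]$ be an interval, and let $I^+$ be its closed $R/T$-neighbourhood. Then*
$$\int_Ie_w(E,T;V)\,dE\le\Big(1+\frac CR\Big)\,h\sum_{E'\in\Gamma\cap I^+}e_w(E',T';V)+\mathrm{negl}.$$

*Proof.* Write $Q_w(\psi)=\|\mathbf B\psi\|^2$, where $\mathbf B$ is linear with values in a Hilbert space. By (4), $\mathbf B$ is continuous on $C_c^\infty(\mathbb R)$.

By Plancherel's theorem, $u\mapsto\int u\,\overline{\psi^{E,T}_t}$ is an isometry from $L^2(\mathbb R)$ into $L^2(dE\,dt/2\pi)$. Likewise, $u\mapsto\int u\,\overline{\psi^{E',T'}_{t'}}$ is an isometry into $L^2(\Gamma\times\mathbb R)$, with $\frac h{2\pi}$ times counting measure on $\Gamma$. This follows from Parseval's identity on an interval of length $2\pi/h\ge T'$. Hence
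$$\psi_t^{E,T}=\frac h{2\pi}\sum_{E'\in\Gamma}\int k(E,t;E',t')\,\psi_{t'}^{E',T'}\,dt',\qquad k=\int\psi_t^{E,T}\,\overline{\psi_{t'}^{E',T'}} .\tag{10}$$
The kernel $k$ defines a contraction between these two $L^2$ spaces, and therefore also between their Hilbert-space-valued versions.

The kernel vanishes unless $|t-t'|\le T'$. Integration by parts gives $|k|\le C_p(1+T|E-E'|)^{-p}$ for every $p$. So (10) converges in $C_c^\infty$, and we may apply $\mathbf B$ termwise.

Restrict to $E\in I$ and $T'\le t\le(R+1)T'$. Only $0\le t'\le(R+2)T'$ contributes. In these ranges Lemma 6 gives
$$\|\mathbf B\psi_t^{E,T}\|^2=(1+O(1/R))\,e_w(E,T),\qquad\|\mathbf B\psi_{t'}^{E',T'}\|^2=(1+O(1/R))\,e_w(E',T').$$
The terms with $E'\notin I^+$ have $T|E-E'|\ge R$, so by Lemma 4(a) their sum is negligible. Applying the contraction property to the remaining terms yields
$$\Big(RT'\int_Ie_w(E,T)\,dE\Big)^{1/2}\le\Big(1+\frac CR\Big)\Big((R+2)T'\,h\sum_{E'\in\Gamma\cap I^+}e_w(E',T')\Big)^{1/2}+\mathrm{negl}.$$
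The right side is bounded by a power of $T$, so squaring proves the lemma. ∎

### 2.4 Changing one site creates mass

**Lemma 8.** *Let $V'=V+\epsilon\delta_y$ with $|E|,\|V\|_\infty,\|V'\|_\infty\le T$, and let $r=\lceil RT\rceil$. Then*
$$\sum_{n=y-r}^{y-1}\big(e_n(E,T;V)+e_n(E,T;V')\big)\ge c\,\epsilon^2T^{-10}-\mathrm{negl}.$$

*Proof.* Take $\psi=\psi^{E,T}$. Let $\tilde a_n=a_n^V-a_n^{V'}$ and $\tilde b_n=b_n^V-b_n^{V'}$. Define $\tilde Q_n(t)$ by (7) with $\tilde a$ in place of $a$, and put $\tilde\Phi_n=\|\tilde a_n\|_{\mathcal K}^2$.

The constant in (6) cancels, so $\tilde a_n=-U\tilde b_n$ for all real $t$. The first identity in (6) holds for the differences when $n<y$. Hence (8) holds for the differences when $n<y$, at all real times. Moreover, $\tilde a_n(\cdot,t)=0$ for $t\le-T$, because $|e^{i\xi m_n}|\le1$. Therefore
$$2\sum_{n=y-r}^{y-1}\big(e_n(V)+e_n(V')\big)\ge\sum_{n=y-r}^{y-1}\tilde Q_n(0)=\int_{-T}^0\big(\tilde\Phi_y-\tilde\Phi_{y-r}\big)\,dt .\tag{11}$$
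We have $\|e^{i\xi m}-e^{i\xi m'}\|_{\mathcal K}\le|m-m'|/\min(\operatorname{Im}m,\operatorname{Im}m')$. By (2) and (3) with $\eta=1/T$, the term $\tilde\Phi_{y-r}$ is negligible on $[-T,0]$.

To bound $\tilde\Phi_y$ from below, consider
$$G(z)=\int_0^\infty e^{-\xi}\big(e^{i\xi m_y^V}-e^{i\xi m_y^{V'}}\big)\,d\xi=\frac{i\epsilon}{(M_y^V+i)(M_y^{V'}+i)},\qquad u(t)=G[\psi_t].$$
By Cauchy–Schwarz, $|u(t)|^2\le\tilde\Phi_y(t)$. Since $|G|\le|\epsilon|$, the function $u$ vanishes for $t\le-T$. Letting $\eta\downarrow0$ in its definition gives $|u(t)|\le C|\epsilon|T^{-1/2}$ for all $t$. By Fourier inversion,
$$\int u(t)e^{itz}\,dt=G(z)\hat\psi(z).$$

Take $z=E+6i(\log T)/T$. Then $|G(z)|\ge c|\epsilon|T^{-2}$. Also $\hat\psi(z)\ge cT^{7/2}$, since $\varphi\ge0$ is supported in $(1/2,1)$. Splitting the integral at $t=0$ gives
$$c|\epsilon|T^{3/2}\le T^{13/2}\|u\|_{L^2(-T,0)}+C|\epsilon|T^{1/2}.$$
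Thus $\int_{-T}^0\tilde\Phi_y\,dt\ge c\epsilon^2T^{-10}$, and (11) completes the proof. ∎

## 3. The random function

Fix $0<s<d$.

**Clocks.** For every large $P_*$ there are $P$ with $P_*\le P\le P_*^{1+o(1)}$ and a map $\theta:X\to\mathbb R/\mathbb Z$ such that
$$\theta(Sx)=\theta(x)+1/P,\qquad\|u\circ\theta\|_s\le CP^{s/d}\|u\|_{C^s(\mathbb R/\mathbb Z)}\quad\text{for all smooth }u.\tag{12}$$
In (LP), let $P$ be the first $q_n\ge P_*$, and put $\theta(x)=(x\bmod P)/P$.

In (QP), Dirichlet's theorem gives $k\ne0$ with $|k|_\infty\le P_*^{1/d}$ and $\|k\cdot\alpha\|\le1/P_*$. Put $P=1/\|k\cdot\alpha\|$ and $\theta(x)=\pm k\cdot x$, with the appropriate sign. The Roth condition gives the upper bound on $P$.

**Scales.** Let $T_1$ be large, $T_{j+1}=T_j^{1+\sigma}$ and $R_j=T_j^{\sigma^2}$. Let $(\theta_j,P_j)$ be a clock for $P_*=T_j^{1+10\sigma}$. Set
$$p_j=\lfloor P_j\rfloor,\qquad h_j=\frac1{R_jT_{j+1}},\qquad K_j=\lceil T_j^\sigma R_j^4\rceil,\qquad N_j=\lceil T_j^\sigma R_j^7\rceil .$$
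Since $P_{j+1}\ge T_j^{1+10\sigma}\,T_j^\sigma R_j^{10}$, for large $T_1$ we have
$$R_j^3T_{j+1}\le P_j\le T_j^2,\qquad P_{j+1}/N_j\ge R_j^2P_j .\tag{13}$$

**Seeds.** Let $\nu=d+2$ and $n_j=\lceil2P_j\rceil$. Fix $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ on $[-1/2,1/2]$. Put
$$Z_j(x)=P_j^{-\nu}\sum_{i\in\mathbb Z}\zeta_{j,\,i\bmod n_j}\;\chi(n_j\theta_j(x)-i),$$
where the $\zeta_{j,i}$ are uniform on $[0,1]$.

**Staircases.** Choose $\chi_j\in C_c^\infty(0,1)$ equal to $1$ on $[1/R_j,1-1/R_j]$, with $\|\chi_j^{(k)}\|_\infty\le C_kR_j^k$ for $k\ge0$. Representing $\theta_{j+1}$ in $[0,1)$, put
$$W_j(x)=h_j\sum_{i=0}^{N_j-1}\omega_{j,i}\;\chi_j(N_j\theta_{j+1}(x)-i),$$
where the $\omega_{j,i}$ are uniform on $\{-K_j,\dots,K_j\}$.

All the variables $\zeta_{j,i}$ and $\omega_{j,i}$ are independent. Define
$$g=\sum_{j\ge1}(Z_j+W_j).$$
By (12),
$$\|Z_j\|_s\le CP_j^{-1},\qquad\|W_j\|_s\le Ch_jK_j(N_jR_j)^sP_{j+1}^{s/d}\le T_j^{-1+s/d+C\sigma}.$$
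Fix $\sigma$ so small that the last exponent is negative. This is possible because $s<d$. Then take $T_1$ so large that these bounds sum to at most $\varepsilon$. Each term of the series ranges over a compact finite-dimensional set, so the law of $g$ has compact support in $C^s$.

We will use the following independence property.

**(Ind)** *Fix $x$, $j$, and an interval $J$ of at most $p_j$ integers. There are distinct indices $i(y)$, $y\in J$, such that $Z_j(S^yx)-P_j^{-\nu}\zeta_{j,i(y)}$ depends on none of the variables $\zeta_{j,i(y')}$, $y'\in J$.*

Indeed, the points $n_j\theta_j(S^yx)$, $y\in J$, are at mutual distance at least $2$ in $\mathbb R/n_j\mathbb Z$. Let $i(y)$ be an integer nearest to the $y$-th point.

## 4. Proof of Theorem 1(i)

Fix $f$ and put
$$F_j=f+\sum_{i\ge1}Z_i+\sum_{i<j}W_i .$$
Then $F_{j+1}=F_j+W_j$, the function $W_j$ is independent of $F_j$, and $F_j\to f+g$ uniformly. All $|F_j|$ are bounded by $B=\|f\|_\infty+\varepsilon$. We consider only $j$ so large that $R_jB+4\le T_j/4$.

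Write $e(x;E,T,F)$ and $e_w(x;E,T,F)$ for $e_0$ and $e_w$ evaluated at the potential $F(S^nx)$. Let $\langle u\rangle_j=p_j^{-1}\sum_{0\le n<p_j}u\circ S^n$. We track the *deficit*
$$\Delta_j(E,\lambda,\gamma)=\int_X\Big(\gamma-\big\langle e(\cdot\,;E,T_j,\lambda F_j)\big\rangle_j\Big)_+d\mu .$$
Set $\gamma_j=T_j^{-4\nu-16}$. We say that an event holds *with overwhelming probability* if it fails with probability $O_p(T_j^{-p})$ for every $p$.

**Proposition 9.** *With overwhelming probability,*
$$\Delta_j(E,\lambda,\gamma_j)\le\gamma_j/4$$
*for all $|E|\le T_j$ and all $R_j^{-1}\le|\lambda|\le R_j$.*

**Proposition 10.** *Fix $\gamma\in[\gamma_j,1]$. With overwhelming probability, uniformly in $\gamma$,*
$$\Delta_{j+1}(E,\lambda,\gamma)\le\sup_{|E'-E|\le T_j^{-1/2}}\Delta_j(E',\lambda,\gamma)+C\gamma/R_j$$
*for all $|E|\le T_j/2$ and all $R_j^{-1}\le|\lambda|\le R_j$.*

By Lemma 4(b),(c), both sides of these inequalities are Lipschitz in $(E,\lambda)$, with constant at most a fixed power of $T_j$. We may therefore take a union bound over a net whose size is a power of $T_j$. So it suffices to treat one pair $(E,\lambda)$, with uniform estimates, and with $\gamma_j/8$ in place of $\gamma_j/4$. In both proofs we drop the index from $T_j,R_j,K_j,N_j$.

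*Proof of Proposition 9.* Fix $x$. Let $V(n)=\lambda F_j(S^nx)$ and $r=\lceil RT\rceil$. Consider the sites $y=2rl$ with $1\le l\le R$. By (13), the disjoint intervals $(y-r,y+r]$ lie in $[0,p_j)$. Put
$$X_y=\sum_{n=y-r}^{y-1}e_n\big(E,T;V1_{(y-r,y+r]}\big).$$
By Lemma 4(c), removing the cutoff changes $X_y$ negligibly.

Apply (Ind) to $[0,p_j)$. Condition on all variables except the $\zeta_{j,i(y)}$ attached to the chosen sites. Then $X_y$ is a function of $\zeta_{j,i(y)}$ alone, so the $X_y$ are independent.

Two values of $\zeta_{j,i(y)}$ at distance at least $1/2$ give values of $V(y)$ at distance at least $T^{-2\nu-1}$. By Lemma 8, at least one of the two gives $X_y\ge T^{-4\nu-13}$. The set of values for which $X_y<T^{-4\nu-13}$ thus has diameter, and hence probability, at most $1/2$.

So, with probability at least $1-2^{-\lfloor R\rfloor}$, some $X_y$ is at least $T^{-4\nu-13}$. Since $e_n\ge0$ and $p_j\le T^2$, this implies $\langle e\rangle_j(x)\ge\gamma_j$. By Fubini, $\mathbb E\Delta_j\le2^{-\lfloor R\rfloor}\gamma_j$. Markov's inequality finishes the proof. ∎

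*Proof of Proposition 10.* Condition on all variables except $\omega_i=\omega_{j,i}$, $0\le i<N$. Denote the supremum in the statement by $\Delta^*$.

Let $\ell=R^2T'$. Let $w$ be the convolution of the uniform distribution on $[0,p_j)$ with the probability vector proportional to $e^{-|n|/\ell}$. Then $w$ is $\ell$-slow. By (13), its mass outside $[-2P_j,2P_j]$ is negligible.

*Step 1: refinement.* For $|k|\le K$ put
$$u_k(x)=e_w(x;E-\lambda h_jk,\,T',\lambda F_j),\qquad\bar u=\frac1{2K+1}\sum_ku_k .$$
The spacing $h=|\lambda|h_j$ satisfies $h\le1/T'$ and $R^2/T\le Kh\le T^{-1/2}$. Apply Lemma 7 with $\Gamma=E+h\mathbb Z$ and $I^+=[E-Kh,E+Kh]$. Since $|I|\ge(1-C/R)(2K+1)h$, we obtain
$$\bar u(x)\ge\Big(1-\frac CR\Big)\frac1{|I|}\int_Ie_w(x;E',T,\lambda F_j)\,dE'-\mathrm{negl}.$$

The function $e_w$ is an average of translates of $\langle e\rangle_j$. The function $t\mapsto(\gamma-t)_+$ is convex, and $(\gamma-(1-\delta)t)_+\le(\gamma-t)_++\delta\gamma$ for $0\le\delta\le1$. Negligible terms are $O(\gamma/R)$, because $\gamma\ge\gamma_j$. Jensen's inequality therefore gives
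$$\int(\gamma-\bar u)_+\,d\mu\le\Delta^*+C\gamma/R.\tag{14}$$

Truncate by setting $v_k=u_k\min(1,\gamma/\bar u)$, with $v_k=0$ where $\bar u=0$. Then $0\le v_k\le u_k$. The mean of $v_k$ over $k$ is $\bar v=\min(\bar u,\gamma)$. In particular, $v_k\le(2K+1)\gamma$.

*Step 2: the staircase shifts the energy.* Call $x$ *good* if $N\theta_{j+1}(x)-i\in[2/R,1-2/R]$ for an integer $i=i(x)$. For good $x$, (13) shows that $W_j(S^nx)=h_j\omega_{i(x)}$ for all $|n|\le RP_j$. Since $P_j\ge RT'$, Lemma 4 gives
$$e_w(x;E,T',\lambda F_{j+1})\ge u_{\omega_{i(x)}}(x)-\mathrm{negl}\ge v_{\omega_{i(x)}}(x)-\mathrm{negl}.\tag{15}$$

Now fix any $x$. Let $\mathcal G$ be the set of integers $n\in[2P_j,\,p_{j+1}-1-2P_j]$ for which $S^nx$ is good. The points $\theta_{j+1}(S^nx)$, $0\le n<p_{j+1}$, are $1/P_{j+1}$-separated. By (13), $\mathcal G$ therefore omits at most a fraction $C/R$ of $[0,p_{j+1})$, and each value of $i(S^nx)$ occurs at most $Cp_{j+1}/N$ times.

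Sum (15) over the points $S^nx$, $n\in\mathcal G$. Because $e\ge0$ and $w$ has negligible mass outside $[-2P_j,2P_j]$, we get
$$\big\langle e(\cdot\,;E,T',\lambda F_{j+1})\big\rangle_{j+1}(x)\ge Y-\mathrm{negl},\qquad Y=\frac1{p_{j+1}}\sum_{n\in\mathcal G}v_{\omega_{i(S^nx)}}(S^nx).$$

*Step 3: concentration.* We have
$$\langle\bar v\rangle_{j+1}(x)-C\gamma/R\le\mathbb EY\le\gamma .$$
Grouping the terms by the value of $i$ writes $Y=\sum_iY_i$. The $Y_i$ are independent, and $0\le Y_i\le C\gamma K/N\le C\gamma/R^3$. Hence $\sum_i\mathbb EY_i^2\le C\gamma^2/R^3$, and Bernstein's inequality gives
$$\mathbb P\big(Y<\mathbb EY-\gamma/R\big)\le e^{-cR}.$$

By Fubini and Markov, with probability at least $1-Re^{-cR}$ this deviation occurs only for a set of $x$ of measure at most $1/R$. Outside that set,
$$\big(\gamma-\langle e\rangle_{j+1}(x)\big)_+\le\langle\gamma-\bar v\rangle_{j+1}(x)+C\gamma/R .$$
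On that set the left side is at most $\gamma$. Integrate over $x$, and use $\gamma-\bar v=(\gamma-\bar u)_+$ together with (14). ∎

**Conclusion.** By Borel–Cantelli, almost surely there is $j_*$ such that both propositions hold for every $j\ge j_*$, the second for each of $\gamma=\gamma_1,\dots,\gamma_j$. Enlarge $j_*$ so that $\sum_{j\ge j_*}C/R_j\le1/4$ and $\sum_{j\ge j_*}T_j^{-1/2}\le1$.

Given $\lambda\ne0$, let $i\ge j_*$ be minimal with $R_i^{-1}\le|\lambda|\le R_i$. Suppose first that $|E|\le T_i/4$. For $j\ge i$, apply Proposition 10 repeatedly down to level $i$, and then Proposition 9. This gives $\Delta_j(E,\lambda,\gamma_i)\le\gamma_i/2$. By Lemma 5,
$$\frac{\gamma_i}2\le\int e(x;E,T_j,\lambda F_j)\,d\mu=\frac1\pi\int L(E';\lambda F_j)\,T_j\big|\hat\varphi(T_j(E'-E))\big|^2\,dE' .$$

The Lyapunov exponent grows at most logarithmically in the energy. It is also jointly upper semicontinuous in the energy and the sampling function, for the uniform norm, because it is an infimum of continuous functions. Since $\int|\hat\varphi|^2=2\pi$, letting $j\to\infty$ gives
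$$L(E;\lambda(f+g))\ge\gamma_i/4 .$$

If $|E|>T_i/4$, then $E$ is at distance at least $2$ from the spectrum, and the Thouless formula gives $L\ge\log2$.

Finally, either $i=j_*$, or $R_{i-1}<\max(|\lambda|,|\lambda|^{-1})$. In the second case $\gamma_i=R_{i-1}^{-A}$ with $A=(4\nu+16)(1+\sigma)/\sigma^2$. This proves Theorem 1(i). ∎

## 5. Proof of Theorem 1(ii)

We use the standard strategy of excluding double resonances, as in [vDK]. The following lemma replaces a large deviation estimate.

**Lemma 11.** *Fix $F\in C^s$, $E\in\mathbb R$ and $a\ge1$. Let $D_n(x,z)=\det(z-H_{F,x}|_{[1,n]})$. As $n\to\infty$, uniformly in $x$,*
$$\tfrac1n\log|D_n(x,E)|\le L(E;F)+o(1).$$
*If $E$ is at distance at least $n^{-a}$ from the zeros of $D_n(x,\cdot)$, the left side equals $L(E;F)+o(1)$.*

*Proof.* We may assume $s<1$. There is $c_0\in(0,1]$ such that, for every $u\in C^s$,
$$\sup_x\Big|\frac1n\sum_{k=1}^nu(S^kx)-\int u\,d\mu\Big|\le Cn^{-c_0}\|u\|_s .$$
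In (QP), approximate $u$ by a Fejér mean whose degree is a small power of $n$, and use the Diophantine condition. In (LP), approximate $u$ by a function of period $n^{1/2+o(1)}$.

Let $z=E+i\eta$ with $0<\eta\le1$. By Cramer's rule, $D_n=\prod_{k=1}^nM_k^{(n)}$, where $M_k^{(n)}$ is defined like $M_k$ but for the interval $[k,n]$. Both $M_k^{(n)}$ and $M_k$ have modulus at least $\eta$, and they differ by $O(\eta^{-2}e^{-c\eta(n-k)})$. By (1) and (2), the function $x\mapsto\log|M_0(z)|$ has $C^s$ norm $O(\eta^{-3})$. Therefore
$$\ell_n(\eta):=\tfrac1n\log|D_n(x,E+i\eta)|=L(E+i\eta;F)+O(\eta^{-4}n^{-c_0}).$$
With $c_1=c_0/10$, both $\ell_n(n^{-c_1})$ and $\ell_n(n^{-2c_1})$ thus equal $L(E;F)+o(1)$.

In terms of the zeros $E_k$ of $D_n$,
$$\ell_n(\eta)=\frac1{2n}\sum_k\log\big((E-E_k)^2+\eta^2\big).$$
This is an increasing convex function of $\log\eta$. Monotonicity gives the upper bound. Convexity and the two known values give $\ell_n(n^{-a-1})\ge L(E;F)-o(1)$. Under the distance assumption, $\ell_n(0)\ge\ell_n(n^{-a-1})-n^{-2}$. ∎

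Let $\Sigma_n(y)$ be the spectrum of $H_{\lambda(f+g),x}$ restricted to $[y-n,y+n]$, and let $a=2\nu+4$. Fix $\lambda\ne0$ and $x$. We claim that almost surely, for all large $n$,
$$\operatorname{dist}(\Sigma_n(y_0),\Sigma_n(y))\ge2n^{-a}\qquad\text{for }y_0\in\{0,1\}\text{ and }3n\le|y|\le3n+2.\tag{16}$$

For large $n$ the two boxes are disjoint and lie in $[-5n,5n]$. Take the least $j$ with $p_j\ge11n$; then $P_j\le n^2$. By (Ind), after conditioning, the potential values in $[-5n,5n]$ are independent, with densities at most $n^{2\nu}/|\lambda|$.

Wegner's estimate [W] states that a box of $m$ independent sites with densities at most $\rho$ has an eigenvalue in a given interval $J$ with probability at most $C\rho m|J|$. Apply it to one box, near each eigenvalue of the other. Then (16) fails with probability at most $Cn^{2+2\nu-a}/|\lambda|=Cn^{-2}/|\lambda|$. Borel–Cantelli proves the claim.

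By Fubini, almost surely (i) holds and, for almost every $(\lambda,x)$, (16) holds for all large $n$. Fix such $g,\lambda,x$. Let $u\ne0$ be a polynomially bounded solution of $Hu=Eu$, and put $L=L(E;\lambda(f+g))>0$.

Suppose $\operatorname{dist}(E,\Sigma_n(y))\ge n^{-a}$. By Cramer's rule and Lemma 11, the Green function of the box from its centre to either end is at most $e^{-(L-o(1))n}$. Hence
$$|u(y)|\le e^{-(L-o(1))n}\big(|u(y-n-1)|+|u(y+n+1)|\big).\tag{17}$$

Choose $y_0\in\{0,1\}$ with $u(y_0)\ne0$. For large $n$, (17) is impossible at $y_0$, so $\operatorname{dist}(E,\Sigma_n(y_0))<n^{-a}$. By (16), inequality (17) then holds whenever $3n\le|y|\le3n+2$. Thus $u$ decays exponentially.

By Schnol's theorem, spectrally almost every energy has a nonzero polynomially bounded solution. So the spectrum is pure point, and the eigenfunctions decay exponentially. ∎

## 6. Proof of Theorem 2

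**Case (LP).** We use [FOV, Theorem 1.2], in the Schrödinger form noted at the end of Section 3 of that paper. It says that if $q_n$-periodic potentials $V_n$ converge uniformly and
$$\sum_{n\ge1}q_n\|V_n-V_{n-1}\|_\infty<\tfrac12\operatorname{Leb}(\operatorname{spec}H_{V_0}),$$
then the Lyapunov exponent of the limit vanishes on a set of positive measure.

Take $V_0=0$, and for $n\ge1$ let $V_n$ be a best $q_n$-periodic approximant of $f$. The sum is at most $2\|f\|_s\sum_nq_nq_{n-1}^{-s}$, and this series converges for $s>1$. So the criterion applies when $\|f\|_s$ is small. The conclusion follows from [S1, LS].

**Case (QP).** The notation below is local to this proof, and $|k|$ is the $\ell^1$ norm. Fix $\tau\in(d,s)$. Choose $\kappa$ so small that $\|k\cdot\alpha\|\ge\kappa|k|^{-\tau}$ for $k\ne0$, and that
$$\mathcal D=\{\rho\in[\tfrac18,\tfrac38]:\|k\cdot\alpha-2\rho\|\ge\kappa|k|^{-\tau}\text{ for all }k\ne0\}$$
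has positive measure.

Let $\rho(E)$ be the fibered rotation number. The integrated density of states equals $1-2\rho(E)$ and is continuous. Hence $\mathcal E=\rho^{-1}(\mathcal D)$ has positive density of states measure. We show that if $\epsilon=\|f\|_s$ is small, then all solutions are bounded for every $E\in\mathcal E$ and every $x$.

Fix $E\in\mathcal E$. Comparison with the free density of states gives $|E|\le3/2$. The free transfer matrix is therefore conjugate to a rotation by a constant $B_0\in SL(2,\mathbb R)$ with $\|B_0\|\le C_0$.

Let $|\cdot|_j$ be the supremum norm on the strip $|\operatorname{Im}x|_\infty\le2^{-j}$. A Littlewood–Paley decomposition gives $f=\sum_{j\ge0}f_j$, with real trigonometric polynomials satisfying $|f_j|_j\le C\epsilon2^{-js}$. Let $A_j$ be the one-step transfer matrix for $f_0+\dots+f_j$, and let $\mathsf R_\rho$ be the rotation by $2\pi\rho$.

We construct real analytic maps $B_j:\mathbb T^d\to SL(2,\mathbb R)$, homotopic to constants, such that
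$$B_j(x+\alpha)^{-1}A_j(x)B_j(x)=\mathsf R_{\rho_j}e^{G_j(x)},\qquad|G_j|_j\le\epsilon_j:=C_1\epsilon2^{-js},\qquad|B_j|_j\le2C_0 .$$
We first choose $C_1$ large, then a constant $K_0$ large, and then $\epsilon$ small. The case $j=0$ is clear.

For the inductive step put $K=K_0(j+1)2^j$ and $\delta_j=K^\tau\epsilon_j$. Since $s>\tau$, we have $\sum_j\delta_j=O(\epsilon)$. The map $B_j$ conjugates the full cocycle to within $C\epsilon_j$ of $\mathsf R_{\rho_j}$, so $\|\rho_j-\rho(E)\|\le C\epsilon_j$. Consequently
$$\|k\cdot\alpha+2m\rho_j\|\ge\tfrac\kappa2K^{-\tau}\qquad\text{for }|k|\le K,\ m\in\{0,\pm1\},\ (k,m)\ne(0,0).$$
For fixed $m$, the numbers $k\cdot\alpha+2m\rho_j$ are also $\kappa(2K)^{-\tau}$-separated modulo $1$. As in Rüssmann [R], it follows that
$$\sum_{k,m}\|k\cdot\alpha+2m\rho_j\|^{-2}\le CK^{2\tau},\tag{18}$$
where the sum runs over the same range.

Let $G^0$ be the $\mathfrak{so}(2)$ component of the mean of $G_j$. Let $G^\flat$ be the Fourier truncation of $G_j-G^0$ to $|k|\le K$. The tail satisfies
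$$|G_j-G^0-G^\flat|_{j+1}\le\epsilon_j\sum_{|k|>K}e^{-\pi2^{-j}|k|}\le Ce^{-K_0}\epsilon_j .$$
Solve
$$\mathsf R_{\rho_j}^{-1}Y(x+\alpha)\mathsf R_{\rho_j}-Y(x)=G^\flat(x)$$
by Fourier series. The divisors are $e^{2\pi i(k\cdot\alpha+2m\rho_j)}-1$. Apply Cauchy–Schwarz, (18), and Parseval's identity on each torus $\operatorname{Im}x=\text{const}$. This gives $|Y|_j\le C\delta_j$.

Define $G'$ by
$$e^{-Y(x+\alpha)}\mathsf R_{\rho_j}e^{G_j}e^{Y}=\mathsf R_{\rho_j}e^{-Y-G^\flat}e^{G_j}e^Y=\mathsf R_{\rho_j}e^{G^0}e^{G'}.$$
As a function of $(Y,G_j,G^\flat,G^0)$, the matrix $G'$ has linear part $G_j-G^0-G^\flat$, and it vanishes when $G_j=G^\flat=G^0=0$. Therefore
$$|G'|_{j+1}\le C(e^{-K_0}+\delta_j)\epsilon_j\le\epsilon_{j+1}/2 .$$

Put $B_{j+1}=B_je^Y$ and $\mathsf R_{\rho_{j+1}}=\mathsf R_{\rho_j}e^{G^0}$. Then $|B_{j+1}|_{j+1}\le C_0\exp(C\sum_i\delta_i)\le2C_0$. Adding $f_{j+1}$ changes $G'$ by at most $CC_0^2\epsilon2^{-(j+1)s}\le\epsilon_{j+1}/2$. This closes the induction.

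The $B_j$ converge uniformly on $\mathbb T^d$, and the limit conjugates the cocycle to a rotation. So all solutions are bounded for $E\in\mathcal E$.

On the set of energies where all solutions are bounded, the maximal spectral measure is equivalent to Lebesgue measure [GP, S2]. The density of states is an average of spectral measures and gives $\mathcal E$ positive mass. Hence $\operatorname{Leb}(\mathcal E)>0$, and every $H_{f,x}$ has a.c. spectrum. ∎
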